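\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Scaling limit of the integer-valued membrane model]{Scaling Limit of the Integer-Valued Membrane Model: Spontaneous Tension and a Phase Transition}
\author{Claude}
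\date{Autonomous unpublished manuscript}

\begin{abstract}
The integer-valued membrane model has a bending rigidity $\beta$ and no lateral tension. We prove that in dimensions three and four, for small $\beta$, the integer constraint generates a tension, and we find its exact asymptotic value. As a result the model has three scaling limits, depending on the size of the system: the continuum membrane model, a mixed field and the Gaussian free field. In dimension three the last regime lasts up to sizes that are doubly exponential in $1/\beta$. We also find the exact asymptotics of the infinite-volume height variance, which was only known to be finite.
\end{abstract}
\maketitle

\section{Introduction}

A random interface over a finite set $\Lambda\subset\Z^d$ is a height function that vanishes outside $\Lambda$ and is sampled with weight $\e^{-H}$. For a semiflexible interface,
\[
H(\varphi)=\sum_{x\in\Z^d}\big(\kappa_1|\nabla\varphi_x|^2+\kappa_2(\Delta\varphi_x)^2\big),
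\]
where $\kappa_1$ is the lateral tension and $\kappa_2$ the bending rigidity. Cipriani, Dan and Hazra \cite{CDH20} found a phase transition in the scaling limit of this model with real heights. On a domain of size $N$, the limit is the continuum membrane model of \cite{CDH19}, a mixed field, or the Gaussian free field, according to whether $\kappa_2/\kappa_1$ is much larger than, comparable to, or much smaller than $N^2$. That model is Gaussian, and its tension is a parameter of the Hamiltonian.

The heights of a crystal surface are integers, and one may ask whether this alone produces a tension. We therefore take $\kappa_1=0$ and study
\begin{equation}\label{eq:model}
\prob_\Lambda(m)\propto\exp\Big(-\frac\beta2\sum_{x\in\Z^d}(\Delta m_x)^2\Big),\qquad m:\Z^d\to\Z,\quad m=0\text{ outside }\Lambda,
\end{equation}
where $\Delta m_x=\sum_{y\sim x}(m_y-m_x)$. This is the integer-valued membrane model, introduced by Nelson \cite{Nel} as the Laplacian roughening model. For its sine-Gordon version, a renormalization group computation of Cuerno and Moro \cite{CM} predicts that a tension is generated.

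The closest rigorous work is the recent paper \cite{CDH26}. It shows that in $d=2$, for small $\beta$, the fluctuations are comparable to those of the real-valued membrane, so the prediction fails there. It also shows that in $d=3,4$ the variance of $m_0$ is bounded in the volume for every $\beta$, although it diverges for real heights. That proof bounds the slopes by integer-valued free fields and applies the mass gap theorem of G\"opfert and Mack \cite{GM}. It gives neither a lower bound nor a scaling limit. We obtain both, and show that the prediction is correct in $d=3,4$.

Here is the heuristic picture. Poisson summation turns \eqref{eq:model} into a gas of integer charges $q$ with weight $\exp(-2\pi^2\beta^{-1}\la q,\Delta^{-2}q\ra)$. A single charge has infinite energy when $d\le4$, and a dipole has finite energy when $d\ge3$. So in $d=3,4$, and only there, one expects a dilute gas of free dipoles without free charges. For a dipole on an edge, $\la q,\Delta^{-2}q\ra$ equals
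\[
\gamma=\gamma_d:=\frac1d\,(-\Delta)^{-1}(0,0).
\]
Its activity is thus $z:=\e^{-2\pi^2\gamma/\beta}$. Independent dipoles would add the term $-2z\sum_e\cos(2\pi\nabla_e\varphi)$ to the Hamiltonian of a real field $\varphi$. Expanding the cosine suggests a tension $\tau$ and a crossover length $\xi$ given by
\begin{equation}\label{eq:tau}
\tau:=8\pi^2\e^{-2\pi^2\gamma/\beta},\qquad \xi:=\sqrt{\beta/\tau}.
\end{equation}
This argument neglects the long-range interaction of the dipoles, all other clusters of charges, and the other minima of the cosine. We prove that its conclusion is nevertheless exact as $\beta\to0$. In $d=3,4$ our results are the following.
\begin{itemize}
\item[(a)] On a domain of size $N$, the scaling limit is the continuum membrane model if $N\ll\xi$, a mixed field if $N$ is comparable to $\xi$, and the Gaussian free field if $N\gg\xi$ (Theorem~\ref{thm:main}). Sizes up to $\exp(\e^{c/\beta})$ are allowed in $d=3$, and up to $\exp(c/\beta^2)$ in $d=4$.
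\item[(b)] In arbitrarily large volumes, the field seen at scale $\xi$ converges to the mixed field on $\R^d$ (Theorem~\ref{thm:main2}).
\item[(c)] The infinite-volume variance of $m_0$ is asymptotic to $\e^{\pi^2\gamma/\beta}/(8\pi^2\sqrt{2\beta})$ in $d=3$, and to $\gamma/(8\beta^2)$ in $d=4$ (Theorem~\ref{thm:main2}).
\end{itemize}

Statement (b) is a fourth-order counterpart of the massive continuum limit of the integer-valued free field in \cite{GM}, whose proof builds on the expansions developed for Debye screening \cite{Bry}. We do not use those results. Our upper bound on variances comes from inserting dipoles into empty regions of the charge gas and computing the second moment of the likelihood ratio, in the spirit of the Chapman--Robbins inequality \cite{CR}. It holds in every volume and gives the sharp constant. The matching lower bound combines a polymer expansion of finite range with a complex translation, as in \cite{MS,FS}. An inequality of Regev and Stephens-Davidowitz \cite{RSD} then forces the limit to be Gaussian.

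\medskip\noindent\emph{Structure of the article.} Section~\ref{sec:results} contains the results, the key estimate (Theorem~\ref{thm:key}) and some open problems. Theorems~\ref{thm:main} and~\ref{thm:main2} are deduced from the key estimate in Sections~\ref{sec:proof1} and~\ref{sec:proof2}. The estimate itself is proved in Section~\ref{sec:key}. Appendix~\ref{app} bounds the energies of clusters of charges.

\medskip\noindent\emph{Notation.} Throughout, $d\in\{3,4\}$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the $\ell^2$ product and norm, and $\dist$ for graph distance. The constants $c,C>0$ depend only on $d$, and in Sections~\ref{sec:proof1} and~\ref{sec:proof2} also on the domain and the test functions. The symbols $o(\cdot)$ and $\sim$ refer to $\beta\to0$.

For an edge $e=(x,x+\mathbf e_i)$ let $p_e=\delta_{x+\mathbf e_i}-\delta_x$ and $\nabla_ev=\la p_e,v\ra$. For a function $u$ on edges let $\nabla^*u=\sum_eu_ep_e$, so that $\nabla^*\nabla=-\Delta$. The array of second differences satisfies $\|\nabla^2v\|=\|\Delta v\|$. The symbol of $-\Delta$ is $a(k)=\sum_i(2-2\cos k_i)$, integrals of symbols are normalized over $[-\pi,\pi]^d$, and $b:=(4d)^2=\max a^2$. The continuum Laplacian is $\Delta_c$.

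\section{Set-up and main results}\label{sec:results}

For a positive definite matrix $A$ on $\Z^d$, let $A_\Lambda^{-1}$ be the inverse of its restriction to $\Lambda$, extended by zero. Then
\begin{equation}\label{eq:varform}
\la f,A_\Lambda^{-1}f\ra=\max_{\supp v\subset\Lambda}\big(2\la f,v\ra-\la v,Av\ra\big).
\end{equation}
With $\tau$ as in \eqref{eq:tau}, put
\[
G_\Lambda=(\beta\Delta^2)_\Lambda^{-1},\qquad M=\beta\Delta^2-\tau\Delta,\qquad \cD(v)=\beta\|\Delta v\|^2+\tau\|\nabla v\|^2 .
\]
Thus $G_\Lambda$ is the covariance of the real-valued membrane, and $M_\Lambda^{-1}$ is that of the semiflexible model of \cite{CDH20} with $\kappa_2/\kappa_1=\xi^2$.

We fix a small $\delta>0$ and then a much smaller $\delta_0>0$, both depending only on $d$, and set
\[
n=\lceil\e^{\delta/\beta}\rceil,\qquad
\ell_\beta=\begin{cases}\exp(\e^{\delta_0/\beta}),&d=3,\\ \exp(\delta_0/\beta^2),&d=4.\end{cases}
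\]
The proofs involve finitely many expressions $n^C\e^{-c/\beta}$, with $c$ and $C$ independent of $\delta$. We choose $\delta$ so that all of them are exponentially small in $1/\beta$.

\subsection{Results on bounded domains}
Let $D\subset\R^d$ be a bounded Lipschitz domain. Let $(w_j)$ be an orthonormal basis of Dirichlet eigenfunctions of $-\Delta_c$ in $D$, with eigenvalues $\nu_j$. The space $\mathcal H^{-s}(D)$ is the completion of $L^2(D)$ for the norm $\|F\|_{-s}^2=\sum_j\nu_j^{-s}(F,w_j)^2$.

For $L=\alpha\Delta_c^2-\alpha'\Delta_c$, with $\alpha,\alpha'\ge0$ not both zero, define
\begin{equation}\label{eq:Sigma}
\cJ(V)=\int\big(\alpha|\Delta_cV|^2+\alpha'|\nabla V|^2\big),\qquad \Sigma(F)=\sup_{V\in C_c^\infty(D)}\Big(2\int FV-\cJ(V)\Big).
\end{equation}
Let $\Psi^L$ be the centered Gaussian field with $\var(\Psi^L,F)=\Sigma(F)$. Its covariance is the Green's function of $L$ on $H_0^2(D)$ if $\alpha>0$, and on $H_0^1(D)$ if $\alpha=0$.

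\begin{theorem}\label{thm:main}
Let $\Lambda_N=ND\cap\Z^d$, and let $\beta=\beta(N)\to0$ in such a way that $\diam\Lambda_N\le\ell_\beta$. Let $m$ have law $\prob_{\Lambda_N}$ and put $\Psi_N(t)=c_Nm_{\lfloor Nt\rfloor}$. In each of the following cases $\Psi_N$ converges in law in $\mathcal H^{-s}(D)$, for every $s>d/2$.
\begin{enumerate}
\item If $N/\xi\to0$ and $c_N=\sqrt\beta\,N^{(d-4)/2}$, the limit is the continuum membrane model $\Psi^{\Delta_c^2}$.
\item If $N^2/\xi^2\to\lambda\in(0,\infty)$ and $c_N=\sqrt\beta\,N^{(d-4)/2}$, the limit is the mixed field $\Psi^{\Delta_c^2-\lambda\Delta_c}$.
\item If $N/\xi\to\infty$ and $c_N=\sqrt\tau\,N^{(d-2)/2}$, the limit is the Gaussian free field $\Psi^{-\Delta_c}$.
\end{enumerate}
If $d=3$, then in cases \textup{(1)} and \textup{(2)} the multilinear interpolation of the rescaled heights also converges in law in $C(\overline D)$.
\end{theorem}

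\begin{remark}
For $\beta=\varkappa/\log N$, case (1) holds if $\varkappa<\pi^2\gamma$, and case (3) holds if $\varkappa\ge\pi^2\gamma$. In $d=3$ the size condition holds whenever $\beta\le c/\log\log N$.
\end{remark}

\subsection{Results in arbitrarily large volumes}

\begin{theorem}\label{thm:main2}
Let $\beta\to0$, and let $\Lambda=\Lambda(\beta)$ be any finite set containing $Q:=[-\tau^{-3},\tau^{-3}]^d\cap\Z^d$.
\begin{enumerate}
\item The height at the origin satisfies
\[
\var_\Lambda(m_0)\sim\frac{\e^{\pi^2\gamma_3/\beta}}{8\pi^2\sqrt{2\beta}}\quad(d=3),\qquad\qquad \var_\Lambda(m_0)\sim\frac{\gamma_4}{8\beta^2}\quad(d=4).
\]
\item Put $\Psi(t)=\sqrt\beta\,\xi^{(d-4)/2}m_{\lfloor\xi t\rfloor}$. For every $F\in C_c(\R^d)$, the variable $\int\Psi F$ converges in law to a centered Gaussian with variance
\[
\int_{\R^d}\frac{|\widehat F(k)|^2}{|k|^4+|k|^2}\,\frac{\mathrm dk}{(2\pi)^d}.
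\]
\end{enumerate}
\end{theorem}

There is no upper bound on $\Lambda$ here. In particular (1) gives the asymptotics of $\sup_\Lambda\var_\Lambda(m_0)$, the quantity shown to be finite in \cite{CDH26}.

\subsection{Main ingredients in the proofs}
Let $\chi_\Lambda(f)=\E_\Lambda\cos\la f,m\ra$. Since $m$ is symmetric, this is its characteristic function. Both theorems rest on the following comparison with the Gaussian semiflexible model.

\begin{theorem}\label{thm:key}
There is $\eps=\eps(\beta)\to0$ such that the following holds for all small $\beta$ and all finite $\Lambda$.
\begin{enumerate}
\item For every $f$ and every finitely supported function $u$ on edges,
\begin{equation}\label{eq:upper}
\var_\Lambda\la f,m\ra\le(1+\eps)\Big(\la f-\nabla^*u,G_\Lambda(f-\nabla^*u)\ra+\frac{\|u\|^2}{\tau}\Big)+\frac C{\beta^3}\sum_{e,e'}\frac{|u_e||u_{e'}|}{(1+\dist(e,e'))^{3(d-2)}}.
\end{equation}
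In particular, if $\diam\Lambda\le\ell_\beta$, then
\begin{equation}\label{eq:upper2}
\var_\Lambda\la f,m\ra\le(1+\eps)\la f,M_\Lambda^{-1}f\ra .
\end{equation}
\item Let $\diam\Lambda\le\ell_\beta$ and $\dist(\supp v,\Lambda^c)\ge n^2$. Then
\begin{equation}\label{eq:lower2}
\var_\Lambda\la Mv,m\ra\ge(1-\eps)\cD(v).
\end{equation}
If moreover $\|Mv\|+\|\nabla v\|_\infty\le n^{-4}$, then
\begin{equation}\label{eq:lower}
\chi_\Lambda(Mv)\le\exp\big(-\tfrac12(1-\eps)\cD(v)\big)+n^{-11}.
\end{equation}
\end{enumerate}
\end{theorem}

We also need some general facts about Gaussian measures on lattices. Poisson summation gives
\begin{equation}\label{eq:poisson}
\chi_\Lambda(f)=\frac{Z(f)}{Z(0)},\qquad Z(f)=\sum_{q\in\Z^\Lambda}\exp\Big(-\frac12\la f+2\pi q,G_\Lambda(f+2\pi q)\ra\Big).
\end{equation}
Write $[f,g]=4\pi^2\la f,G_\Lambda g\ra$. The \emph{charge gas} is the law $\prob^*$ on $\Z^\Lambda$ with mass function $\mu(q)\propto\e^{-[q,q]/2}$.

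\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $\E_\Lambda\e^{\la f,m\ra}=\e^{\la f,G_\Lambda f\ra/2}\,\E^*\cos([f,q]/2\pi)$, and $4\pi^2\var_\Lambda\la f,m\ra=[f,f]-\E^*[f,q]^2$.
\item $\E^*\e^{[f,q]}\le\e^{[f,f]/2}$. The probability that $q$ is nonzero at $k$ given sites is at most $(2\e^{-2\pi^2/(b\beta)})^k$.
\item $\chi_\Lambda(f)\ge\exp(-\frac12\var_\Lambda\la f,m\ra)$.
\item If $\Lambda\subset\Lambda'$, then $\chi_\Lambda(f)\ge\chi_{\Lambda'}(f)$ and $\var_\Lambda\la f,m\ra\le\var_{\Lambda'}\la f,m\ra$ for all $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \eqref{eq:poisson} at an imaginary argument, together with its expansion to second order. Again by \eqref{eq:poisson}, $\E^*\e^{[f,q]}=\e^{[f,f]/2}\chi_\Lambda(2\pi f)$, which gives the first claim of (2). Consequently $\E^*\e^{\la v,q\ra}\le\exp(b\beta\|v\|^2/8\pi^2)$. Take $v=\pm4\pi^2/(b\beta)$ at the given sites and $v=0$ elsewhere, apply Markov's inequality and sum over the signs. This proves the second claim.

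The main theorem of \cite{RSD} states that, for a lattice $\mathcal L$ in Euclidean space and $\rho(A)=\sum_{x\in A}\e^{-\pi|x|^2}$,
\[
\rho(\mathcal L+x)^2\rho(\mathcal L+y)^2\le\rho(\mathcal L)^2\rho(\mathcal L+x+y)\rho(\mathcal L+x-y).
\]
By \eqref{eq:poisson} it gives $\chi(f)^2\chi(g)^2\le\chi(f+g)\chi(f-g)$. Taking $g=f$ and iterating, we get $\chi(f)\ge\chi(2^{-j}f)^{4^j}$, and $j\to\infty$ gives (3). We also get $\chi(f+g)+\chi(f-g)\ge2\chi(f)\chi(g)$. Since $\prob_\Lambda$ is $\prob_{\Lambda'}$ conditioned to vanish outside $\Lambda$, integration over $g\in[-\pi,\pi]^{\Lambda'\setminus\Lambda}$ yields
\[
\chi_\Lambda(f)=\frac{\int\chi_{\Lambda'}(f+g)\,\mathrm dg}{\int\chi_{\Lambda'}(g)\,\mathrm dg}\ge\chi_{\Lambda'}(f).
\]
Expanding at $f=0$ compares the variances.
\end{proof}

Finally, if $f$ has finite support and sum zero, then
\begin{equation}\label{eq:green}
\beta\la f,G_\Lambda f\ra\uparrow\int|\widehat f|^2a^{-2}\qquad\text{as }\Lambda\uparrow\Z^d.
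\end{equation}
This follows from \eqref{eq:varform}, because $\Delta^{-1}f\in\ell^2$ and the Laplacians of finitely supported functions are dense in $\ell^2$. For $f=p_e$ the limit is $\gamma$. In particular $\|\nabla v\|_\infty^2\le\gamma\|\Delta v\|^2$ for finitely supported $v$.

\subsection{Open problems and discussions}
\begin{enumerate}
\item We do not determine the macroscopic limit for $N>\ell_\beta$. The dipoles screen single charges, and we expect these to produce a mass at a scale of the same form as $\ell_\beta$, with a larger constant in place of $\delta_0$. Our estimates give the corresponding lower bound. Indeed, \eqref{eq:lower2} with a smooth bump $v$ of width $c\ell_\beta$ yields $f$ with $\var_\Lambda\la f,m\ra\ge c\,\ell_\beta^2\|f\|^2/\tau$. So in $d=3$ the operator norm of the covariance is, in large volumes, at least doubly exponential in $1/\beta$.
\item The proofs use the quadratic form of the energy. It would be interesting to treat integer heights with energy $\sum_xV(\Delta m_x)$, for instance with $V(s)=\beta|s|$.
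\item In $d=3$, Theorem~\ref{thm:main} gives the limit of the rescaled maximum in cases (1) and (2). We do not know the limit law of the maximum in the other cases.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof1}

Put $\alpha_N=\beta N^{d-4}/c_N^2$ and $\alpha_N'=\tau N^{d-2}/c_N^2$. In the three cases $(\alpha_N,\alpha_N')$ converges to $(\alpha,\alpha')=(1,0)$, $(1,\lambda)$ and $(0,1)$ respectively. We use \eqref{eq:Sigma} with these values.

For $F\in L^2(D)$, extended by zero, we have $(\Psi_N,F)=\la f_N,m\ra$, where $f_N(x)$ is $c_N$ times the integral of $F$ over $(x+[0,1)^d)/N$. For $V\in C_c^\infty(D)$ put $v_N(x)=V(x/N)/c_N$. Convergence of Riemann sums gives
\begin{equation}\label{eq:riemann}
\cD(v_N)\to\cJ(V),\qquad\la f_N,v_N\ra\to\int FV .
\end{equation}
The next lemma is the Gaussian computation of \cite{CDH20}. We include a variational proof, which covers Lipschitz domains.

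\begin{lemma}\label{lem:gauss}
We have $\la f_N,M_{\Lambda_N}^{-1}f_N\ra\le C\|F\|_{L^2}^2$, with $C$ independent of $F$, and $\la f_N,M_{\Lambda_N}^{-1}f_N\ra\to\Sigma(F)$. In case \textup{(1)} the same holds with $G_{\Lambda_N}$ in place of $M_{\Lambda_N}^{-1}$.
\end{lemma}

\begin{proof}
For $v$ supported in $\Lambda_N$ let $U(t)=c_Nv(\lfloor Nt\rfloor)$. Write $\nabla_N$ and $\Delta_N$ for difference quotients of mesh $1/N$. Then
\[
2\la f_N,v\ra-\cD(v)=2\int FU-\alpha_N\|\Delta_NU\|_{L^2}^2-\alpha_N'\|\nabla_NU\|_{L^2}^2 .
\]
The discrete Poincar\'e inequality gives $\|U\|_{L^2}\le C\|\nabla_NU\|_{L^2}\le C\|\Delta_NU\|_{L^2}$. With \eqref{eq:varform} this proves the first claim, and shows that the maximizers have bounded norm and bounded energy.

A weak limit of the maximizers vanishes outside $\overline D$. It lies in $H^2(\R^d)$ if $\alpha>0$, and in $H^1(\R^d)$ otherwise. As $D$ is Lipschitz, it lies in $H_0^2(D)$ or $H_0^1(D)$ respectively. By weak lower semicontinuity, the upper limit of the maxima is at most $\Sigma(F)$. The lower limit is at least $\Sigma(F)$ by \eqref{eq:riemann}. For the last claim replace $\alpha_N'$ by $0$.
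\end{proof}

\subsection{Finite dimensional convergence}\label{sec:fdd}
By linearity it suffices to show that $\la f_N,m\ra$ converges in law to $\mathcal N(0,\Sigma(F))$. Passing to subsequences, we may assume that $N<n^{10}$ for all $N$, or that $N\ge n^{10}$ for all $N$.

If $N<n^{10}$, we are in case (1), and $\prob^*(q\ne0)\to0$ by Lemma~\ref{lem:basic}(2). Lemmas~\ref{lem:basic}(1) and~\ref{lem:gauss} then give convergence of the Laplace transforms.

Let $N\ge n^{10}$. Fix $V\in C_c^\infty(D)$ and put $g_N=Mv_N$. Then
\[
\|g_N\|\le Cc_NN^{-d/2}\le C/N,\qquad\|\nabla v_N\|_\infty\le\frac C{Nc_N}\le\frac C{\sqrt{\beta N}},\qquad\dist(\supp v_N,\Lambda_N^c)\ge cN .
\]
So for each $s\in\R$, the bound \eqref{eq:lower} applies to $sv_N$ once $N$ is large. Together with Lemma~\ref{lem:basic}(3) and \eqref{eq:upper2} it gives
\[
\exp\big(-\tfrac12(1+\eps)s^2\cD(v_N)\big)\le\chi_{\Lambda_N}(sg_N)\le\exp\big(-\tfrac12(1-\eps)s^2\cD(v_N)\big)+n^{-11}.
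\]
Hence $\la g_N,m\ra$ converges in law to $\mathcal N(0,\cJ(V))$. Next, \eqref{eq:upper2}, \eqref{eq:riemann} and Lemma~\ref{lem:gauss} give
\[
\limsup_N\var\la f_N-g_N,m\ra\le\Sigma(F)-2\int FV+\cJ(V)=\cJ(V-V_F).
\]
Here $V_F=L^{-1}F$ is the maximizer of \eqref{eq:Sigma} in the completion of $C_c^\infty(D)$ for $\cJ$, and $\cJ(V_F)=\Sigma(F)$. Letting $V\to V_F$ proves the claim.

\subsection{Tightness}
By \eqref{eq:upper2} and Lemma~\ref{lem:gauss}, $\E\|\Psi_N\|_{-s}^2\le C\sum_j\nu_j^{-s}$. The sum is finite for $s>d/2$ by Weyl's law. Since $\mathcal H^{-s'}(D)$ embeds compactly in $\mathcal H^{-s}(D)$ for $s'<s$, the sequence is tight.

Let $d=3$, in case (1) or (2). By \eqref{eq:green},
\[
\la\delta_x-\delta_y,G_\Lambda(\delta_x-\delta_y)\ra\le\beta^{-1}\int|1-\e^{ik\cdot(x-y)}|^2a^{-2}\le C|x-y|/\beta .
\]
By Lemma~\ref{lem:basic}(1), $m_x-m_y$ is sub-Gaussian with this variance. As $c_N^2=\beta/N$, the interpolation $\widetilde\Psi_N$ satisfies $\E|\widetilde\Psi_N(t)-\widetilde\Psi_N(t')|^8\le C|t-t'|^4$. It also vanishes outside a fixed bounded set. Kolmogorov's criterion gives tightness in the uniform norm. It follows that $\widetilde\Psi_N-\Psi_N\to0$ uniformly in probability, which identifies the limit. \qed

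\section{Proof of Theorem~\ref{thm:main2}}\label{sec:proof2}

Let $g$ and $g_\xi$ be the Green's functions of $-\Delta$ and $-\Delta+\xi^{-2}$ on $\Z^d$. Then $\varpi=\xi^{-2}g_\xi$ is a probability measure. We use the standard bounds $g(x)\le C(1+|x|)^{2-d}$ and $|\nabla g(x)|\le C(1+|x|)^{1-d}$. The Green's function of $M$ on $\Z^d$ is
\[
h=\tau^{-1}g*\varpi=\tau^{-1}(g-g_\xi).
\]
Hence $0\le h\le g/\tau$ and $-\Delta h=\varpi/\tau$. Since $a(k)\sim|k|^2$ at the origin,
\begin{equation}\label{eq:h0}
\cD(h)=h(0)=\frac1\beta\int\frac1{a(a+\xi^{-2})}\sim\begin{cases}\xi/(4\pi\beta),&d=3,\\ (\log\xi)/(8\pi^2\beta),&d=4.\end{cases}
\end{equation}
By \eqref{eq:tau}, these are asymptotic to the expressions in part (1).

\subsection{An upper bound in every volume}
Let $f$ have finite support and put $v=h*f$. Apply \eqref{eq:upper} with $u=\tau\nabla v$ on the edges that meet $\Lambda$, and $u=0$ elsewhere. On $\Lambda$ we have $f-\nabla^*u=\beta\Delta^2v$. By \eqref{eq:varform}, the bracket in \eqref{eq:upper} is therefore at most $\cD(v)=\la f,h*f\ra$.

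If $d=4$, the kernel in the last term of \eqref{eq:upper} is summable, so that term is $o(\|u\|^2/\tau)$. If $d=3$, the kernel lies in $\ell^{4/3}$, and $\|u\|_{8/5}\le\|\nabla g\|_{8/5}\|f\|_1\le C\|f\|_1$. Young's inequality then gives, for every finite $\Lambda$,
\begin{equation}\label{eq:allvol}
\var_\Lambda\la f,m\ra\le(1+o(1))\la f,h*f\ra+C\beta^{-3}\|f\|_1^2\,\mathbf 1_{\{d=3\}} .
\end{equation}

\subsection{The variance}
With $f=\delta_0$, the bound \eqref{eq:allvol} gives $\var_\Lambda(m_0)\le(1+o(1))h(0)$.

For the lower bound let $\eta$ be the supremum of $h$ over $|x|_\infty\ge\tau^{-3}/2$. Then $\eta\le C\tau^2$. Put $w=\min(h,\eta)$ and $v=h-w$. We have
\[
\cD(w)\le C\|\nabla w\|^2\le C\la\nabla w,\nabla h\ra=C\la w,\varpi\ra/\tau\le C\tau .
\]
Write $\delta_0=Mv+Mw$. By \eqref{eq:upper2} and \eqref{eq:varform}, $\var_Q\la Mw,m\ra\le2\cD(w)\le C\tau$. The support of $v$ is at distance at least $n^2$ from $Q^c$. So \eqref{eq:lower2} gives $\var_Q\la Mv,m\ra\ge(1-\eps)\cD(v)=(1-o(1))h(0)$. By Lemma~\ref{lem:basic}(4) and the triangle inequality,
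\[
\var_\Lambda(m_0)\ge\var_Q(m_0)\ge(1-o(1))h(0).
\]
With \eqref{eq:h0} this proves (1).

\subsection{The field at scale $\xi$}
Use the notation of Section~\ref{sec:proof1} with $D=\R^d$ and $N=\xi$, so that $\alpha_N=\alpha_N'=1$. Then $\Sigma(F)$ is the integral in (2). In Fourier variables rescaled by $\xi$, the part of $\la f_N,h*f_N\ra$ with $|k|\le R$ converges by dominated convergence, and the rest is at most $C\|F\|_{L^2}^2/R^2$. Thus $\la f_N,h*f_N\ra\to\Sigma(F)$.

We now repeat the case $N\ge n^{10}$ of Section~\ref{sec:fdd}, with two changes. First, we apply \eqref{eq:lower} in $Q$ and use $\chi_\Lambda\le\chi_Q$. Second, we use \eqref{eq:allvol} in place of \eqref{eq:upper2}. Its last term is negligible, because $\|f_N\|_1^2+\|g_N\|_1^2\le Cc_N^2$, and $c_N^2=\beta/\xi$ when $d=3$. This proves (2). \qed

\section{Proof of Theorem~\ref{thm:key}}\label{sec:key}

Both parts use a polynomial approximation of $1/\lambda$, a standard source of finite range decompositions \cite{Bau}:
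\begin{equation}\label{eq:Pn}
P_n(\lambda)=\frac1b\sum_{j=0}^{n-1}\Big(1-\frac\lambda b\Big)^j=\frac{1-(1-\lambda/b)^n}{\lambda}.
\end{equation}
On $[0,b]$ it satisfies $1/b\le P_n(\lambda)\le\min(n/b,1/\lambda)$. The operator $P_n(\Delta^2)$ has range less than $2n$. We will use the estimate
\begin{equation}\label{eq:tail}
\int|\widehat p_e|^2a^{-2}(1-a^2/b)^n\le\int a^{-1}\e^{-na^2/b}\le Cn^{-1/4}.
\end{equation}
Recall that $z=\e^{-2\pi^2\gamma/\beta}$ and $\tau=8\pi^2z$.

\subsection{Insertion of dipoles: proof of Theorem~\ref{thm:key}(1)}
By Lemma~\ref{lem:basic}(1), we need a lower bound on the fluctuations of the charges. We obtain it by constructing a random variable $W$ whose covariance with $q$ is known and whose second moment can be computed.

\medskip\noindent\emph{Step 1: reduction to a large box.}
Let $\Lambda'\supset\Lambda$ be a box, and put $w=G_\Lambda(f-\nabla^*u)$ and $f'=\nabla^*u+\beta\Delta^2w$. Then $f'=f$ on $\Lambda$, and
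\[
\la f'-\nabla^*u,G_{\Lambda'}(f'-\nabla^*u)\ra=\beta\|\Delta w\|^2=\la f-\nabla^*u,G_\Lambda(f-\nabla^*u)\ra .
\]
By Lemma~\ref{lem:basic}(4), it is therefore enough to prove \eqref{eq:upper} in a box as large as we wish, depending on $u$ and $\beta$.

The kernel $\la p_e,\Delta^{-2}p_{e'}\ra$ on $\Z^d$ is $O((1+\dist(e,e'))^{2-d})$, because its symbol is smooth away from $0$ with $j$-th derivatives $O(|k|^{-2-j})$. By \eqref{eq:green} and polarization, we may thus assume that
\begin{equation}\label{eq:J}
\e^{[p_e,p_e]/2}\le z^{-1},\qquad|[p_e,p_{e'}]|\le C\beta^{-1}(1+\dist(e,e'))^{2-d}
\end{equation}
for the finitely many edges used below, and that these edges are far from the boundary.

Let $B_e$ be the set of sites within distance $2n$ of $e$. Call $e$ \emph{free} if $q=0$ on $B_e$. Put $r_e=(1-\Delta^2/b)^np_e$. Then $G_\Lambda(p_e-r_e)=\beta^{-1}P_n(\Delta^2)p_e$ is supported in $B_e$. Using also \eqref{eq:green} and \eqref{eq:tail}, we obtain
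\begin{equation}\label{eq:free}
[p_e,q]=[r_e,q]\quad\text{if $e$ is free},\qquad\qquad[r_e,r_e]\le C\beta^{-1}n^{-1/4}=o(1).
\end{equation}
Let $\eta=\e^{-\pi^2/(b\beta)}$. By Lemma~\ref{lem:basic}(2), if $k$ edges have disjoint sets $B_e$, the probability that none of them is free is at most $\eta^k$.

\medskip\noindent\emph{Step 2: the insertion rule.}
Fix an integer $K\ge8b\gamma+1$, so that $z^{-2}\eta^{K/2}\le\eta^{1/2}$. For an edge $e$ consider the translates $e^j=e+6jn\mathbf e_1$, $0\le j<K$. The sets $B_{e^j}$ are disjoint. Let $A_{e,j}$ be the event that $e^j$ is the first free edge in this list. Let $A_{e,K}$ be the event that none is free, and set $e^K=e$. Define $T_e=e^j$ on $A_{e,j}$.

For $0\le j\le K$, writing $p=p_{e^j}$, let
\[
W_{e,j}(q)=\frac12\sum_{s=\pm1}s\,\mathbf 1_{A_{e,j}}(q-sp)\frac{\mu(q-sp)}{\mu(q)} .
\]
Put
\[
W_e=\sum_{j=0}^KW_{e,j},\qquad W=\sum_eu_eW_e,\qquad\rho=\sum_eu_ep_{T_e}.
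\]
A change of variables gives $\E^*(W_e\Phi)=\frac12\E^*\big(\Phi(q+p_{T_e})-\Phi(q-p_{T_e})\big)$. In particular $\E^*(W[f,q])=\E^*[f,\rho]$. Since $[f,q]^2\ge2W[f,q]-W^2$, Lemma~\ref{lem:basic}(1) yields
\begin{equation}\label{eq:CR}
4\pi^2\var_\Lambda\la f,m\ra\le\E^*[f-\rho,f-\rho]+\E^*W^2-\E^*[\rho,\rho].
\end{equation}
The edge $T_e$ is a translate of $e$ by at most $6Kn$ steps. Telescoping gives $|\la\rho-\nabla^*u,v\ra|\le Cn\|u\|\|\nabla^2v\|$ for every $v$. By \eqref{eq:varform},
\begin{equation}\label{eq:move}
[\rho-\nabla^*u,\rho-\nabla^*u]\le Cn^2\beta^{-1}\|u\|^2=o(\beta/z)\|u\|^2 .
\end{equation}

\medskip\noindent\emph{Step 3: second moments.}
We have $\mu(q)/\mu(q+sp)=\e^{[p,p]/2+s[p,q]}$. Hence
\[
\E^*W_{e,j}^2\le z^{-1}\E^*\big(\mathbf 1_{A_{e,j}}\cosh[p,q]\big).
\]
For $j=0$ the two terms in $W_{e,0}$ have disjoint supports, so this bound holds with an extra factor $\frac12$. By \eqref{eq:free} and Lemma~\ref{lem:basic}(2),
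\begin{equation}\label{eq:W0}
\E^*W_{e,0}^2\le\frac{1+o(1)}{2z}.
\end{equation}
For $0<j<K$ the event $A_{e,j}$ has probability at most $\eta$, and \eqref{eq:free} applies to $e^j$. For $j=K$ the event has probability at most $\eta^K$, and $\E^*\cosh^2[p,q]\le\e^{2[p,p]}\le z^{-4}$. In both cases the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Wj}
\E^*W_{e,j}^2\le C\eta^{1/2}/z\qquad(1\le j\le K).
\end{equation}

Now consider two of the variables $W_{e,j}$, say $X$ and $X'$, with events $A,A'$ and dipoles $p,p'$. Suppose that $A$ is invariant under adding $\pm p'$, and $A'$ under adding $\pm p$. In the sum that defines $\E^*XX'$, replace $q$ by $q+sp+s'p'$ and use
\[
\frac{\mu(q+sp)\,\mu(q+s'p')}{\mu(q+sp+s'p')}=\mu(q)\,\e^{ss'[p,p']}.
\]
This gives the exact formula
\begin{equation}\label{eq:sinh}
\E^*XX'=\prob^*(A\cap A')\sinh[p,p'].
\end{equation}

\medskip\noindent\emph{Step 4: summation.}
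We have
\[
\E^*W^2-\E^*[\rho,\rho]=\sum_{e,e'}u_eu_{e'}R_{ee'},\qquad R_{ee'}=\E^*W_eW_{e'}-\E^*[p_{T_e},p_{T_{e'}}].
\]
Suppose first that $\dist(e,e')>12Kn$. Then the translates of $e$ and of $e'$ are at distance at least $\dist(e,e')/2>2n$ from each other, and \eqref{eq:sinh} applies to every pair $W_{e,j},W_{e',j'}$. With $J=[p_{T_e},p_{T_{e'}}]$, the bound \eqref{eq:J} gives $|J|\le1$ and
\[
|R_{ee'}|=|\E^*(\sinh J-J)|\le C\beta^{-3}\dist(e,e')^{-3(d-2)}.
\]

For each $e$ there remain at most $Cn^d$ edges $e'$. The variable $W_{e,0}$ vanishes unless $q=\pm p_e$ on $B_e$. So $W_{e,0}W_{e',0}=0$ if $e'\ne e$ and $\dist(e,e')\le2n$. If $\dist(e,e')>2n$, then $|\E^*W_{e,0}W_{e',0}|\le1$ by \eqref{eq:sinh} and \eqref{eq:J}. All other products have expectation $O(\eta^{1/4}/z)$ by \eqref{eq:W0} and \eqref{eq:Wj}. Finally $|[p_{T_e},p_{T_{e'}}]|\le C/\beta$. The remaining pairs therefore contribute at most
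\[
\Big(\frac{1+o(1)}{2z}+Cn^d\Big(\frac1\beta+\frac{\eta^{1/4}}z\Big)\Big)\|u\|^2=\frac{1+o(1)}{2z}\|u\|^2 .
\]
Insert these bounds and \eqref{eq:move} in \eqref{eq:CR}, and divide by $4\pi^2$. This proves \eqref{eq:upper}.

For \eqref{eq:upper2} take $v=M_\Lambda^{-1}f$ and $u=\tau\nabla v$. The bracket in \eqref{eq:upper} equals $\cD(v)=\la f,M_\Lambda^{-1}f\ra$. The last term is at most $C\beta^{-3}(\log\ell_\beta)\|u\|^2=o(\|u\|^2/\tau)$. \qed

\subsection{Complex translation: proof of Theorem~\ref{thm:key}(2)}
It suffices to prove \eqref{eq:lower}. Indeed, in \eqref{eq:lower2} we may normalize $v$ by $\cD(v)=n^{-10}$. Then $\|Mv\|^2\le C\cD(v)$ and $\|\nabla v\|_\infty^2\le\gamma\cD(v)/\beta$, so \eqref{eq:lower} applies. The bound $\var_\Lambda\la Mv,m\ra\ge2(1-\chi_\Lambda(Mv))$ now gives \eqref{eq:lower2}, after enlarging $\eps$.

Let $\Delta^2_\Lambda$ be the restriction of $\Delta^2$ to $\Lambda$, and put
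\[
f=Mv,\qquad\Gamma=\beta^{-1}P_n(\Delta_\Lambda^2),\qquad G'=G_\Lambda-\Gamma\ge0,\qquad v'=v-\tau\Gamma\Delta v .
\]
At distance more than $2n$ from $\Lambda^c$, the operator $\Gamma$ acts as the convolution $\beta^{-1}P_n(\Delta^2)$. We have $\|\Gamma\|\le n/\beta$, and $\|\tau\Delta v\|\le\|f\|\le n^{-4}$ by Plancherel's theorem. It follows that
\begin{equation}\label{eq:vprime}
2\pi\|\Gamma f\|_\infty\le1,\quad\|\nabla v'\|_\infty\le n^{-2},\quad\|\nabla v'\|\le(1+o(1))\|\nabla v\|,\quad\|\Delta v'\|\le2\|\Delta v\| .
\end{equation}

\medskip\noindent\emph{Step 1: a polymer gas.}
For $\zeta\in\mathbb C^\Lambda$ let
\[
\Xi(\zeta)=\sum_{q\in\Z^\Lambda}z_q\,\e^{2\pi i\la q,\zeta\ra},\qquad z_q=\e^{-2\pi^2\la q,\Gamma q\ra}\le\e^{-2\pi^2\|q\|^2/(b\beta)} .
\]
Let $\psi$ be a centered Gaussian field with covariance $G'$. By \eqref{eq:poisson},
\begin{equation}\label{eq:Zpsi}
Z(f)=\E\big[\e^{i\la f,\psi\ra-\la f,\Gamma f\ra/2}\,\Xi(\psi+i\Gamma f)\big].
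\end{equation}
By Poisson summation the integrand equals $\sum_m\e^{i\la f,m\ra}\phi(m-\psi)$, where $\phi$ is the Gaussian density with covariance $\Gamma$. Its modulus is therefore at most $\Xi(\psi)$, and $\E\,\Xi(\psi)=Z(0)$.

A \emph{polymer} is a nonzero $\omega\in\Z^\Lambda$ whose support is connected by steps of length at most $2n$. Two polymers are compatible if their supports are more than $2n$ apart. Then $\Xi(\zeta)$ is the partition function of compatible families, with weights $w_\omega=z_\omega\e^{2\pi i\la\omega,\zeta\ra}$.

We use the Koteck\'y--Preiss theorem \cite{KP}, in the form of \cite[Theorem~1]{Uel}. Suppose that $\bar w_\omega,s_\omega\ge0$ satisfy $\sum_\omega\bar w_\omega\e^{s_\omega}<\infty$, and that for every $\omega$ the sum of $\bar w_{\omega'}\e^{s_{\omega'}}$ over all $\omega'$ incompatible with $\omega$ is at most $s_\omega$. Then, whenever $|w_\omega|\le\bar w_\omega$, the partition function equals
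\[
\exp\sum_{k\ge1}\sum_{\omega_1,\dots,\omega_k}\varphi^T(\omega_1,\dots,\omega_k)\prod_jw_{\omega_j}.
\]
The coefficients $\varphi^T$ are real and symmetric, depend only on the compatibility relation, and satisfy
\begin{equation}\label{eq:KP}
\sum_{k\ge1}k\sum_{\omega_2,\dots,\omega_k}|\varphi^T(\omega_1,\dots,\omega_k)|\prod_{j\ge2}\bar w_{\omega_j}\le\e^{s_{\omega_1}} .
\end{equation}
At most $(Cn^d)^k$ polymers with $\|\omega\|^2=k$ contain a given site. So the hypotheses hold with
\[
\bar w_\omega=2z_\omega\e^{\|\omega\|^2},\qquad s_\omega=\|\omega\|^2/n .
\]

\medskip\noindent\emph{Step 2: removing charged and large polymers.}
Call $\omega$ \emph{neutral} if $\sum_x\omega_x=0$. Call it \emph{bad} if it meets $\supp v'$ and either is not neutral or has $\|\omega\|^2\ge\sqrt n$.

A polymer that meets $\supp v'$ and has $\|\omega\|^2<\sqrt n$ has diameter at most $2n^{3/2}$. It is thus more than $2n$ away from $\Lambda^c$, and $\beta\la\omega,\Gamma\omega\ra$ equals the energy $\cE_n(\omega)$ of Appendix~\ref{app}. By Lemma~\ref{lem:energy}(4) and the bound $\beta\Gamma\ge1/b$, every bad polymer has $\beta\la\omega,\Gamma\omega\ra\ge\theta_n$. Here $\theta_n=cn^{1/8}$ if $d=3$, and $\theta_n=c\log n$ if $d=4$. Consequently, for $\delta_0$ small enough,
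\[
\sum_{\omega\text{ bad}}\bar w_\omega\e^{s_\omega}\le|\Lambda|\,\e^{-\pi^2\theta_n/\beta}\sum_{k\ge1}\big(Cn^d\e^{-\pi^2/(b\beta)}\big)^k\le n^{-12}.
\]
This is the only place in part (2) where the bound on $\diam\Lambda$ is used.

Let $\widetilde\Xi$ be the partition function without bad polymers. By \eqref{eq:KP}, $|\log\Xi(\zeta)-\log\widetilde\Xi(\zeta)|\le n^{-12}$ whenever $2\pi\|\operatorname{Im}\zeta\|_\infty\le1$. Let $\widetilde Z(f)$ be the right side of \eqref{eq:Zpsi} with $\widetilde\Xi$ in place of $\Xi$. Using \eqref{eq:vprime} and the bound on the integrand of \eqref{eq:Zpsi}, we get
\begin{equation}\label{eq:discard}
|Z(f)-\widetilde Z(f)|\le2n^{-12}Z(0),\qquad\E\,\widetilde\Xi(\psi)\le(1+2n^{-12})Z(0).
\end{equation}

\medskip\noindent\emph{Step 3: the translation.}
Let $g=\beta\Delta^2v$, so that $G_\Lambda g=v$ and $\Gamma f+G'g=v'$. The identity
\[
\E\,\Phi(\psi)=\e^{\la g,G'g\ra/2}\,\E\big[\e^{-i\la g,\psi\ra}\Phi(\psi+iG'g)\big]
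\]
holds when $\Phi$ is the exponential of a linear form. We apply it term by term to $\widetilde Z(f)$. The resulting real exponent is
\[
-\tfrac12\la f,G_\Lambda f\ra+\tfrac12\la f-g,G'(f-g)\ra\le-\la f,v\ra+\tfrac12\la g,v\ra,
\]
because $G'\le G_\Lambda$. Hence
\begin{equation}\label{eq:shift}
|\widetilde Z(f)|\le\exp\big(-\cD(v)+\tfrac\beta2\|\Delta v\|^2\big)\,\E\,|\widetilde\Xi(\psi+iv')| .
\end{equation}

Put $y_\omega=2\pi\la\omega,v'\ra$. A remaining polymer with $y_\omega\ne0$ is neutral and has diameter at most $2n^{3/2}$. So $|y_\omega|\le Cn^{-1/2}\|\omega\|^2$ by \eqref{eq:vprime}, and the expansion of $\log\widetilde\Xi$ converges at $\psi+iv'$. The symmetry $\omega\mapsto-\omega$ turns its exponentials into cosines, and $\operatorname{Re}\cos(x+iy)=\cos x\cosh y$. Therefore $|\widetilde\Xi(\psi+iv')|\le\e^S\,\widetilde\Xi(\psi)$, where
\[
S=\sum_{k\ge1}\sum_{\omega_1,\dots,\omega_k}|\varphi^T(\omega_1,\dots,\omega_k)|\Big(\cosh\Big(\sum_jy_{\omega_j}\Big)-1\Big)\prod_jz_{\omega_j}
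\]
and the sums exclude bad polymers. We have $\cosh(\sum_jy_j)-1\le\frac12\,2^{k-1}\e^{\sum_j|y_j|}\sum_jy_j^2$. By symmetry and \eqref{eq:KP},
\begin{equation}\label{eq:S}
S\le2\pi^2\sum_{\omega\text{ not bad}}z_\omega\,\la\omega,v'\ra^2\exp\big(Cn^{-1/2}\|\omega\|^2\big).
\end{equation}

\medskip\noindent\emph{Step 4: only dipoles contribute to the tension.}
A polymer that contributes to \eqref{eq:S} is neutral, has $\|\omega\|^2<\sqrt n$, and lies in a cube $Q_\omega$ of side $n^2$ centered at one of its sites. For a given site $x$, at most $n^C(Cn^d)^k$ of these polymers have $\|\omega\|^2=k$ and $x\in Q_\omega$. There are three types.
\begin{itemize}
\item If $\omega=\pm p_e$, then $z_\omega=(1+o(1))z$ by Lemma~\ref{lem:energy}(2). These polymers contribute at most $(1+o(1))4\pi^2z\|\nabla v'\|^2=(1+o(1))\frac\tau2\|\nabla v'\|^2$.
\item If $\omega$ is any other polymer with $\sum_xx\,\omega_x\ne0$, then $z_\omega\le z\,\e^{-c\|\omega\|^2/\beta}$ by Lemma~\ref{lem:energy}(3). Neutrality gives $\la\omega,v'\ra^2\le n^C\sum_{Q_\omega}|\nabla v'|^2$. These polymers contribute $o(\tau)\|\nabla v'\|^2$.
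\item If $\sum_xx\,\omega_x=0$, then $\omega$ annihilates affine functions, so $\la\omega,v'\ra^2\le n^C\sum_{Q_\omega}|\nabla^2v'|^2$. Since $z_\omega\le\e^{-c\|\omega\|^2/\beta}$, these polymers contribute $o(\beta)\|\Delta v'\|^2$.
\end{itemize}
With \eqref{eq:vprime} we conclude that $S\le\frac\tau2\|\nabla v\|^2+o(1)\cD(v)$. Now \eqref{eq:discard} and \eqref{eq:shift} give
\[
\chi_\Lambda(f)\le(1+2n^{-12})\exp\big(-\tfrac12(1-o(1))\cD(v)\big)+2n^{-12},
\]
which proves \eqref{eq:lower}. \qed

\appendix
\section{Energies of clusters of charges}\label{app}

For a finitely supported $q:\Z^d\to\Z$ put $\cE_n(q)=\la q,P_n(\Delta^2)q\ra$.

\begin{lemma}\label{lem:energy}
The following hold for all sufficiently large $n$.
\begin{enumerate}
\item $\cE_n(q)\ge\|q\|^2/b$.
\item $\gamma-Cn^{-1/4}\le\cE_n(p_e)\le\gamma$.
\item If $\sum_xq_x=0$, $\sum_xx\,q_x\ne0$ and $q$ is not of the form $\pm p_e$, then $\cE_n(q)\ge\gamma+c\|q\|^2$.
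\item If $\sum_xq_x\ne0$, then $\cE_n(q)\ge cn^{1/8}$ in $d=3$, and $\cE_n(q)\ge c\log n$ in $d=4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from \eqref{eq:Pn} and \eqref{eq:tail}. Write $k=\|q\|^2$.

\medskip\noindent\emph{Proof of \textup{(3)}.}
The expected number of visits of simple random walk to its starting point is $2d^2\gamma_d$. It equals $1.5163\ldots$ in $d=3$ and $1.2394\ldots$ in $d=4$ \cite[Section~5.9]{Fin}. Thus
\[
\gamma_3<0.0843,\qquad\gamma_4<0.0388 .
\]
The number $k$ is even. Part (1) settles $k\ge14$ in $d=3$ and $k\ge10$ in $d=4$.

For the other values we show that $\la q,H(-\Delta)q\ra\ge\gamma+c$, where $H$ belongs to a finite list of continuous functions on $[0,4d]$ with $H(a)\le a^{-2}$. This suffices, since $\min(P_n(a^2),H(a))\to H(a)$ uniformly by Dini's theorem.

\emph{The case $k=2$.} Here $q=\delta_x-\delta_y$ with $x,y$ not adjacent. Take $H(a)=\int_0^Rt\e^{-ta}\,\mathrm dt$. The heat kernel $K_t=\e^{t\Delta}\delta_0$ is strictly decreasing in the absolute value of each coordinate. So
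\[
\la q,H(-\Delta)q\ra=2\int_0^Rt\big(K_t(0)-K_t(x-y)\big)\,\mathrm dt
\]
is smallest at $x-y=2\mathbf e_1$ or $x-y=\mathbf e_1+\mathbf e_2$. For large $R$ both values exceed $2\int_0^\infty t(K_t(0)-K_t(\mathbf e_1))\,\mathrm dt=\gamma$.

\emph{The cases $k\ge4$ in $d=4$, and $k\ge6$ in $d=3$.} Let $T$ be an upper bound for the sum of $|q_xq_y|$ over all edges $xy$. Then $\la q,-\Delta q\ra\le ka_0$ with $a_0=2d+2T/k$. Taking for $H$ the tangent to $a^{-2}$ at $a_0$ gives the lower bound $k/a_0^2$.

Since $\Z^d$ is bipartite, we may take $T=\|q\|_1^2/4\le k^2/4$. In $d=4$ this gives $k/(8+k/2)^2\ge0.04$ for $k=4,6,8$.

In $d=3$, if some $|q_x|\ge2$, then $\|q\|_1\le k-2$. Otherwise $q=\pm1$ on $k$ sites, and these span at most $\frac k2\log_2k$ edges. The last fact follows by induction: a coordinate hyperplane that splits the sites into $k_1$ and $k_2$ is crossed by at most $\min(k_1,k_2)$ of their edges. So we may take $T=7,12,16,25$ for $k=6,8,10,12$. In each case $k/a_0^2\ge0.0864$.

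\emph{The case $k=4$ in $d=3$.} With $y=6-a$, take
\[
H(a)=\frac{337+129y+31y^2+3y^3}{12500}.
\]
Then $1-a^2H(a)=(1-a/5)^2(1-a/10)^2(1+3a/5)\ge0$. The variable $y$ is the symbol of the adjacency matrix. Counting walks, we find that the kernel of $12500\,H(-\Delta)$ is nonnegative. It equals $523$ at distance $0$, $174$ at distance $1$, and $31$ or $62$ at distance $2$. It is at most $18$ at larger distances.

The configuration $q$ has two charges $+1$ and two charges $-1$. Let $Y$ be the sum of the kernel over the four pairs of opposite charges, minus its sum over the two pairs of equal charges. If all four opposite pairs were adjacent, $q$ would be an alternating square, and $\sum_xx\,q_x$ would vanish. If exactly three are adjacent, the charges form a path, and $Y\le3\cdot174+18-2\cdot31=478$. Otherwise $Y\le2\cdot174+2\cdot62=472$. Hence
\[
\la q,H(-\Delta)q\ra\ge\frac{4\cdot523-2\cdot478}{12500}>0.09 .
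\]

\medskip\noindent\emph{Proof of \textup{(4)}.}
Since $(1-x)^n\le1/(1+nx)$ on $[0,1]$, we have $P_n(\lambda)\ge1/(\lambda+b/n)$. Put $R=n^{1/4}$. The Cauchy--Schwarz inequality gives, for every finitely supported $w$,
\begin{equation}\label{eq:test}
\la q,w\ra^2\le\cE_n(q)\big(\|\Delta w\|^2+bR^{-4}\|w\|^2\big).
\end{equation}
The support of $q$ has at most $k$ points. In the rest of the proof distances are Euclidean.

Let $d=3$. Mollifying an indicator gives $0\le w\le1$ with $w=1$ on $\supp q$, with $|\Delta w|\le CR^{-2}$, and with support within distance $2R$ of $\supp q$. Then \eqref{eq:test} gives $\cE_n(q)\ge cR/k$. Together with (1), this yields $\cE_n(q)\ge c\sqrt R$.

Let $d=4$. Call a scale $s\in\{1,2,4,\dots\}\cap[1,R]$ \emph{regular} if no two points of $\supp q$ have distance in $[s,4s]$. Let $\mathsf N(s)$ be the largest size of a subset of $\supp q$ with mutual distances at least $s$. Suppose that $x,y\in\supp q$ have distance in $[s,4s]$. A set with mutual distances at least $8s$ has at most one point within distance $s$ of $\{x,y\}$. Removing that point and adding $x$ and $y$ shows that $\mathsf N(s)\ge\mathsf N(8s)+1$. So at most $3k$ scales are not regular, and the number $J$ of regular scales is at least $\log_2R-3k$.

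At a regular scale $s$, being at distance less than $s$ is an equivalence relation on $\supp q$. Some class has nonzero total charge; let $x_s$ be one of its points. Fix a smooth function $\vartheta$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. For a suitable sign, $w_s=\pm\vartheta((\cdot-x_s)/s)$ satisfies $\la q,w_s\ra\ge1$. For $s\le s'$ we have
\[
|\la\Delta w_s,\Delta w_{s'}\ra|+R^{-4}|\la w_s,w_{s'}\ra|\le C(s/s')^2 .
\]
Taking for $w$ in \eqref{eq:test} the sum of the $w_s$ over all regular scales, we get $J^2\le CJ\,\cE_n(q)$. Thus $\cE_n(q)\ge c(\log_2R-3k)$. Together with (1), this yields $\cE_n(q)\ge c\log n$.
\end{proof}

\end{document}
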